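\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newcommand{\C}{\mathbb{C}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\DD}{\mathbb{D}}\newcommand{\TT}{\mathbb{T}}
\newcommand{\D}{\mathscr{D}}\newcommand{\CC}{\mathfrak{C}}
\newcommand{\E}{\mathcal{E}}\newcommand{\F}{\mathcal{F}}\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}\newcommand{\V}{\mathcal{V}}\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Oc}{\mathcal{O}}\newcommand{\A}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}\newcommand{\m}{\mathfrak{m}}\newcommand{\p}{\mathfrak{p}}
\newcommand{\z}{\mathfrak{z}}\newcommand{\n}{\mathfrak{n}}\newcommand{\uf}{\mathfrak{u}}
\newcommand{\vf}{\mathfrak{v}}\newcommand{\kf}{\mathfrak{k}}\newcommand{\lf}{\mathfrak{l}}
\newcommand{\cf}{\mathfrak{c}}\newcommand{\qf}{\mathfrak{q}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\res}{res}
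\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Wt}{Wt}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\MHM}{MHM}\DeclareMathOperator{\conv}{conv}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{A generalized Springer correspondence for coherent sheaves on commuting stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We decompose the derived category of coherent sheaves on the commuting stack of an arbitrary connected complex reductive group. The components are indexed by Lusztig's cuspidal data together with a rational slope. Each is generated by one object, induced from the Hodge associated graded of a cuspidal $D$-module, and we compute its Ext algebra. The main step is a characterization of cuspidal $D$-modules by their syzygies, which comes from a Hodge-theoretic resolution of the diagonal. For $\GL_n$ the components are indexed by convex lattice paths. As corollaries, we prove that the cuspidal and Catalan DG modules are isomorphic, as expected by Ma, and a conjecture of P\u{a}durariu and Toda on quasi-BPS categories.
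\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The commuting stack and the elliptic Hall algebra}
Let $G$ be a connected reductive group over $\C$ with Lie algebra $\g$, maximal torus $T$ and Weyl group $W$. The commuting stack $\CC_G$ is the quotient by $G$ of the derived zero fiber of the commutator $\g^2\to\g$. We write $\D_G=D^b\Coh(\CC_G)$.

For $G=\GL_n$ this is the moduli stack of sheaves of length $n$ on the plane. Under parabolic induction, the localized equivariant K-theory of these stacks contains the positive half of the elliptic Hall algebra \cite{SV13}. That algebra has a basis indexed by convex lattice paths \cite{BS12}.

Hodge theory supplies distinguished objects of $\D_G$. Ginzburg \cite{Gin12} identified the associated graded of the Harish-Chandra $D$-module with the structure sheaf of the normalized isospectral commuting variety. Ma \cite{Ma24} showed that the associated graded of a cuspidal $D$-module for $\SL_n$ lifts a generator of the elliptic Hall algebra, and deduced a rational version of Haiman's master formula. Boixeda Alvarez, Hameister and Ma \cite{BHM26} treated non-coprime slopes. We show that sheaves of this kind account for all of $\D_G$, for every $G$.

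\subsection{The main theorem}
A simple equivariant $D$-module $N$ on the Lie algebra of a semisimple group is \emph{cuspidal} if all its proper parabolic restrictions vanish. Let $\Sc_N$ be its associated graded for the Hodge filtration.

A \emph{cuspidal datum} is a triple $\cf=(L,N,\nu)$. Here $L\supset T$ is a Levi subgroup with derived group $L'$ and connected center $Z$, $N$ is a cuspidal module for $L'$, and $\nu$ is a character of $Z$ through which $Z\cap L'$ acts on $N$. We extend $\nu$ to the rational weight of $T$ that vanishes on the coroots of $L$, and call it the \emph{slope}.

Fix a $W$-invariant rational inner product on weights. Let $P_\nu$ be the parabolic subgroup with roots $\{\alpha:(\nu,\alpha)\geq0\}$ and $M_\nu\supset L$ its Levi subgroup. Choose a parabolic $P\subset P_\nu$ with Levi $L$, put $\z=\operatorname{Lie}Z$, and define
\[
\F_\cf=\Sc_N\boxtimes\C[\z^2]\in\D_L,\qquad \G_\cf=\Ind_P\F_\cf\in\D_G,\qquad W_\cf=N_{M_\nu}(L)/L,
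\]
where $Z$ acts on $\F_\cf$ by $\nu$. Let $\D_\cf$ be the thick subcategory generated by $\G_\cf$.

\begin{maintheorem}\label{thmA}
The object $\G_\cf$ depends only on the conjugacy class of $\cf$.
\begin{enumerate}
\item The categories $\D_\cf$ form a semiorthogonal decomposition of $\D_G$. That is, they generate $\D_G$ as a triangulated category, and $\Hom(\D_{\cf_1},\D_{\cf_2})=0$ if $\cf_1,\cf_2$ are not conjugate and $|\nu_1|\geq|\nu_2|$.
\item There is an isomorphism of graded algebras
\[
\Ext^*(\G_\cf,\G_\cf)\cong\bigl(\C[\z^2]\otimes\Sym(\z[-2])\bigr)\rtimes W_\cf .
\]
\item The category $\D_\cf$ has a bounded t-structure with heart $\Coh^{W_\cf}(\z^2)$.
\end{enumerate}
\end{maintheorem}

In particular, $K_0(\CC_G)$ is free on the conjugacy classes of pairs consisting of a cuspidal datum $\cf$ and an irreducible representation of $W_\cf$. This is the shape of Lusztig's generalized Springer correspondence \cite{Lus84}.

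We do not determine the higher products on the algebra in (2), and we do not claim that $\D_\cf$ is the derived category of an orbifold. The analogous assertion for $D$-modules fails \cite{Gun17}.

\subsection{Cuspidal modules and syzygies}
Let $\Pi$ be the convex hull of $W\cdot2\rho$. For semisimple $G$, let $\TT_G^\circ\subset\D_G$ consist of the objects whose Tor modules over $\C[\g^2]$ have all weights in the interior of $\Pi$; see Section \ref{sec:weights}. This condition involves no $D$-modules, yet it singles out the cuspidal ones.

\begin{maintheorem}[a case of Theorem \ref{thm:cusp}]\label{thmB}
Let $G$ be semisimple. Each $\Sc_N$ lies in $\TT_G^\circ$. The complex $\RHom(\Sc_N,\Sc_{N'})$ is $\C$ if $N\cong N'$ and zero otherwise. Every object of $\TT_G^\circ$ is a direct sum of shifts of the sheaves $\Sc_N$.
\end{maintheorem}

\subsection{Applications to $\GL_n$}
A cuspidal datum for $\GL_n$ is a multiset of primitive vectors $(n_i,m_i)$ with $n_i>0$ and $\sum n_i=n$, that is, a convex lattice path. The group $W_\cf$ permutes equal vectors. Thus Theorem \ref{thmA} lifts the convex path decomposition of the elliptic Hall algebra to categories.

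For coprime $m,n$ there are two known lifts of the generator of slope $m/n$. One is the cuspidal sheaf $\Sc_{m/n}$. The other is the Catalan DG module $\A'_{m/n}$, which goes back to Negu\c{t} \cite{Neg15} and is recalled in Section \ref{sec:GL}. In \cite{Ma24} the two are expected to be isomorphic, and it is left open whether the second is a sheaf; see also \cite{GN25}. The Catalan module also appears in the work of P\u{a}durariu and Toda on Donaldson--Thomas theory of $\C^3$ \cite{PT24,PT23}. They conjecture that it generates their quasi-BPS category $\TT_{\GL_n}(m/n)$.

\begin{maintheorem}\label{thmC}
Let $n\geq1$, $m\in\mathbb Z$ and $k=\gcd(m,n)$.
\begin{enumerate}
\item If $k=1$, then $\A'_{m/n}\cong\Sc_{m/n}$, equivariantly and up to a shift of the bigrading. In particular $\A'_{m/n}$ is a Cohen--Macaulay sheaf.
\item If $k=1$, then $\A'_{m/n}\boxtimes-$ is an equivalence from the derived category of the derived commuting scheme of $\mathfrak{gl}_1$ onto $\TT_{\GL_n}(m/n)$. The reduced quasi-BPS category is equivalent to $D^b\Coh(\C^2)$.
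\item For any $k$, the category $\TT_{\GL_n}(m/n)$ is generated by one Cohen--Macaulay sheaf, whose Ext algebra is $\C[\C^{3k}]\rtimes S_k$.
\end{enumerate}
\end{maintheorem}

\subsection{Method and earlier work}
Compactifying $G$ gives a sequence of coherent approximations to the diagonal of $\CC_G$. Consecutive terms differ by parabolically induced objects, which are orthogonal to $\TT_G^\circ$. The first term is the Hodge associated graded of the diagonal $D$-module on $\g/G\times\g/G$, and Lusztig's theory decomposes it. This proves Theorem \ref{thmB}. Theorem \ref{thmA} then follows from a Mackey formula.

The weight estimates of Section \ref{sec:ind} adapt the window method \cite{Tel00,HL15,SVdB21}. For $\GL_n$, the coarse decomposition by slopes (Proposition \ref{prop:slopes}) is due to P\u{a}durariu and Toda \cite{PT24}, and our proof of it follows the same pattern. What we add is the structure of the pieces. The idea that window categories are classical limits of categories of $D$-modules is also theirs \cite{PT25}. Compactifying a diagonal by means of a compactification of $G$ is an idea of Drinfeld; see \cite{Gai17}.

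The $D$-module counterpart of the slope zero part of Theorem \ref{thmA} is due to Gunningham \cite{Gun18}. Li, Nadler and Yun \cite{LNY24} decompose the cocenter of the affine Hecke category, which is Langlands dual to the multiplicative commuting stack. Finally, we recall that work of Cautis, P\u{a}durariu and Toda on the case $G=\GL_n$ has been announced. We have not seen it, and it may overlap with that case of our results.

\section{Weights and parabolic induction}\label{sec:ind}

\subsection{Conventions}
We identify $\g$ with $\g^*$ by an invariant form. For a linear algebraic group $H$ with Lie algebra $\mathfrak h$, put
\[
S_H=\C[\mathfrak h^2],\qquad A_H=S_H\otimes\wedge\mathfrak h^*,\qquad d\xi=\langle\xi,[x,y]\rangle\quad(\xi\in\mathfrak h^*),
\]
with $\mathfrak h^*$ in degree $-1$. Then $\D_G$ is the derived category of equivariant DG $A_G$-modules with cohomology finitely generated over $S_G$. An equivariant $S_G$-module killed by the commutator equations is an object of $\D_G$. Morphisms between such objects are equivariant $S_G$-linear maps.

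For a subspace $\vf\subset\g$ write $\E|_\vf=\E\otimes^L_{S_G}\C[\vf^2]$. If $M$ is a Levi subgroup, then $A_M\subset A_G\otimes_{S_G}S_M$, so $\E|_\m\in\D_M$. For a parabolic $P=MU$ define
\[
\Ind_P:\D_M\to\D_G,\qquad \Ind_P\F=R\Gamma\bigl(G/P,\;G\times^P(\F\otimes_{A_M}A_P)\bigr).
\]
This is pull-push along $\CC_M\leftarrow\CC_P\to\CC_G$, and it is transitive. All three stacks have virtual dimension zero and trivial canonical bundle. Hence $\Ind_P$ commutes with the Grothendieck duality $\DD=\RHom_{S_G}(-,S_G)[\dim G]$.

Let $G'$ be the derived group and $Z$ the connected center of $G$. Then $\D_G$ is the summand of $\D_{G'\times Z}$ on which the kernel of $G'\times Z\to G$ acts trivially. So we may assume $G=G'\times Z$ when convenient.

\subsection{Weights}\label{sec:weights}
A cocharacter $\lambda$ of $T$ determines a parabolic $P_\lambda=M_\lambda U_\lambda$, with positive $\lambda$-weights on $\uf_\lambda$. Let $\eta_\lambda$ be the sum of these weights. It is the maximum of $\lambda$ on $\Pi=\conv(W\cdot2\rho)=\sum_\alpha[0,\alpha]$, where $\alpha$ runs over all roots. The maximum is attained on the face $\det\uf_\lambda+\Pi_{M_\lambda}$.

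For $\E\in\D_G$, let $\Wt\E$ be the set of $T$-weights in the cohomology of $\E|_{\mathfrak t}$. It is finite and $W$-stable, and $\Wt\DD\E=-\Wt\E$. For a $W$-invariant rational weight $\nu$, define thick subcategories
\[
\TT_G(\nu)=\{\E:\Wt\E\subset\nu+\Pi\},\qquad \TT^\circ_G(\nu)=\{\E:\Wt\E\subset\nu+\Pi^\circ\},
\]
where $\Pi^\circ$ is the relative interior. Put $\epsilon_\lambda(\E)=\max\langle\lambda,\Wt\E\rangle-\eta_\lambda$. Then $\TT_G(\nu)$ is defined by $\epsilon_\lambda\leq\langle\lambda,\nu\rangle$ for all $\lambda$. For $\TT_G^\circ(\nu)$ the inequality must be strict for noncentral $\lambda$.

\begin{lem}\label{lem:wt}
Let $P_\lambda=MU$. The set of $\lambda$-weights of $\E|_\m$ is $\langle\lambda,\Wt\E\rangle$. If these are at most $j$, then so are the weights of $\E|_\p$, and $\E|_\p\to\E|_\m$ is a quasi-isomorphism in weight $j$.
\end{lem}
\begin{proof}
The support of a nonzero weight summand of $\E|_\m$ contains a closed $M$-orbit of commuting pairs. Such an orbit consists of semisimple pairs \cite{Ric88}, so it meets $\mathfrak t^2$. This proves the first claim. The second is the graded Nakayama lemma, since the coordinates on $\uf^2$ have negative weights.
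\end{proof}

\subsection{Restriction}
With $P_\lambda=MU$ and $u=\dim\uf$, define
\[
r^k_\lambda\E=(\E|_\m)_{\eta_\lambda+k}\otimes\det\uf^*[-u]\in\D_M,
\]
where the subscript selects a $\lambda$-weight. Its weights are those $\chi-\det\uf$ with $\chi\in\Wt\E$ and $\langle\lambda,\chi\rangle=\eta_\lambda+k$.

\begin{prop}\label{prop:adj}
Suppose that $\epsilon_\lambda(\E)\leq k$ and that $\F\in\D_M$ has $\lambda$-weights at least $k$. There is a natural isomorphism
\[
\RHom(\Ind_{P_\lambda}\F,\E)\cong\RHom(\F,r_\lambda^k\E).
\]
In particular, the left side vanishes if $\epsilon_\lambda(\E)<k$.
\end{prop}
\begin{proof}
Write $P=P_\lambda$. By Serre duality on $G/P$, the left side is $\RHom(\F,\E^\sharp)$, where
\[
\E^\sharp=R\Gamma\bigl(U,\RHom_{A_G}(A_P,\E)\bigr)\otimes\det\uf\,[u].
\]
Factor $A_G\to A_P$ through $A'=A_G\otimes_{S_G}S_P\cong A_P\otimes\wedge\p^\perp$, and note that $\p^\perp\cong\uf$. We have
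\[
\RHom_{A_G}(A',\E)=\E|_\p\otimes(\det\uf^*)^{\otimes2}[-2u].
\]
Passing from $A'$ to $A_P$ tensors this complex with $\Sym(\uf^*[-2])$. Applying $R\Gamma(U,-)$ tensors it with $\wedge\uf^*$. In both cases the differential is twisted. As $\uf^*$ has negative weights, neither step raises the top weight, and the natural $A_M$-linear maps back to the original complex are quasi-isomorphisms in the top weight. By Lemma \ref{lem:wt}, $\E^\sharp$ has weights at most $k$, and its part of weight $k$ is $r^k_\lambda\E$.
\end{proof}

\subsection{A Mackey formula}
We use the following standard estimate; compare \cite{Tel00}.

\begin{lem}\label{lem:BB}
Let $\C^*$ act on a smooth projective variety $X$ and trivially on $\mathbb A^r$. Let $\V$ be an equivariant perfect complex on $X\times\mathbb A^r$. For a fixed component $F\subset X$, let $X_F$ be its attracting cell and $N_F$ the negative weight part of its normal bundle. Then $R\Gamma(\V)$ has a finite filtration with pieces $R\Gamma_{X_F}(\V)$. If $\V|_F\otimes\det N_F$ has weights at most $j$, then so does $R\Gamma_{X_F}(\V)$, and its part of weight $j$ is that of
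\[
R\Gamma(F,\V|_F\otimes\det N_F)[-\operatorname{rk}N_F].
\]
\end{lem}
\begin{proof}
The Bia{\l}ynicki-Birula decomposition is filtrable. Local cohomology along $X_F$ is filtered by symmetric powers of the normal bundle of $X_F$, twisted by its determinant and shifted by its rank. This bundle restricts to $N_F$. Functions on the affine bundle $X_F\to F$ are filtered by symmetric powers of a bundle of negative weights. Only the zeroth powers contribute to weight $j$.
\end{proof}

\begin{prop}\label{prop:mackey}
Let $Q$ be a parabolic with Levi $L$, and let $\F\in\TT_L(\nu)$. Let $\lambda$ be a cocharacter, $M=M_\lambda$, and $k=\max_{w\in W}\langle\lambda,w\nu\rangle$. Then $\epsilon_\lambda(\Ind_Q\F)\leq k$, and hence
\[
\Wt\Ind_Q\F\subset\Pi+\conv(W\nu).
\]
Moreover, $r^k_\lambda\Ind_Q\F$ has a functorial finite filtration indexed by $w\in W_M\backslash W/W_L$, such that:
\begin{enumerate}
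\item the piece at $w$ vanishes if $\langle\lambda,w\nu\rangle<k$;
\item it vanishes if $\F\in\TT_L^\circ(\nu)$ and $wLw^{-1}\not\subset M$;
\item it is naturally isomorphic to $w\F$ if $wLw^{-1}=M$ and $\langle\lambda,w\nu\rangle=k$.
\end{enumerate}
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:BB} to $X=G/Q$ and $\V=(G\times^Q(\F\otimes_{A_L}A_Q))|_\m$. The fixed components are the $M$-orbits of the points $wQ$. After conjugating $Q$ and $\F$, we may take $w=1$.

Split the nilradical of $\qf$ as $\vf=\vf_+\oplus\vf_0\oplus\vf_-$ by the sign of the $\lambda$-weight. Let $\pm\eta_\pm$ be the weight of $\det\vf_\pm$, so that $\eta_\lambda=\eta_\lambda^L+\eta_++\eta_-$. Filter $A_Q$ by exterior degree in $\vf^*$. Since $\qf^\perp\cong\vf$, the fiber of $\V$ at $Q$ acquires a filtration with associated graded
\begin{equation}\label{eq:fiber}
\F|_{\lf\cap\m}\otimes\C[\vf_0^2]\otimes\wedge\bigl(\vf^*\oplus(\vf_+\oplus\vf_-)^{\oplus2}\bigr),
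\end{equation}
with the exterior generators in degree $-1$. The top weight of the exterior algebra is $2\eta_++\eta_-$, and the fiber of $N_F$ is $\vf_+^*$. So the piece has weights at most $\eta_\lambda+\epsilon_\lambda(\F)$. We have $\epsilon_\lambda(\F)\leq\langle\lambda,\nu\rangle$, with strict inequality if $\F\in\TT^\circ_L(\nu)$ and $\lambda$ is not central in $L$. This proves the bound, (1) and (2).

Now let $L=M$, so that $F$ is a point. We claim that the fiber is isomorphic to \eqref{eq:fiber} as an $A_M$-module. To see this, resolve $A_Q$ over $S_G$ by adjoining Koszul generators $\theta\in(\qf^\perp)^{\oplus2}$. The map $A_G\to A_Q$ lifts $M$-equivariantly to this resolution. The lift sends $\xi\in\g^*$ to $\xi|_\qf$ plus a linear combination of the $\theta$, with coefficients linear in $x,y$. For $\xi\in\m^*$ these coefficients have nonzero $\lambda$-weight, so they vanish on $\m^2$. The differentials of $\theta$ and of $\vf^*$ also vanish on $\m^2$. This proves the claim.

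The top weight of the exterior algebra in \eqref{eq:fiber} occurs on one line. Its tensor product with $\det\vf_+^*[-\dim\vf_+]$ is
\[
\det\vf_+\otimes\det\vf_-^*\,[\dim\vf_++\dim\vf_-]=\det\uf_\lambda\,[\dim\uf_\lambda].
\]
This cancels the twist in the definition of $r^k_\lambda$, which proves (3).
\end{proof}

\section{Hodge filtrations on equivariant $D$-modules}

\subsection{Generalized Springer theory}
In this section a module is a $G$-equivariant regular holonomic $D$-module on $\g$. We write $\ind_P$ and $\res_P$ for parabolic induction and restriction of modules.

\begin{thm}[\cite{Lus84,Lus87,Lus88,Mir04,Gun18}]\label{thm:lus}\leavevmode
\begin{enumerate}
\item The functors $\ind_P$ and $\res_P$ are t-exact. The two adjoints of $\ind_P$ are the restrictions for $P$ and for the opposite parabolic.
\item Every simple module is a summand of some $\ind_P(N\boxtimes V)$, where $P$ has Levi $L$, $N$ is cuspidal for $L'$, and $V$ is a $D$-module on the center $\z$ of $\lf$.
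\item For semisimple $G$ there are finitely many cuspidal modules. Each is the clean extension of an irreducible local system on a distinguished nilpotent orbit. Its singular support consists of pairs of nilpotent elements.
\item Let $N$ be an $L$-equivariant cuspidal module with open orbit $\mathbb O$. The group $N_G(L)/L$ fixes its isomorphism class. The local system $\mathcal L$ defined by $N$ on $Y_0=G\times^L(\mathbb O+\z_{\mathrm{reg}})$ is equivariant for $N_G(L)/L$. The module $\ind_P(N\boxtimes\Oc_\z)$ is the minimal extension of the direct image of $\mathcal L$ to the image of $Y_0$ in $\g$.
\end{enumerate}
\end{thm}

\subsection{Associated graded}
We use the following facts about mixed Hodge modules on a smooth variety $X$.

First, the associated graded for the Hodge filtration is a t-exact functor $\gr:D^b\MHM(X)\to D^b\Coh(T^*X)$. It takes modules to Cohen--Macaulay sheaves and commutes with duality. It commutes with projective direct images, which are computed on $T^*X$ by Laumon's formula \cite{Sai88,Sai90,Sai00,Lau83}.

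Second, the filtered $D$-module underlying a polarizable pure Hodge module is a direct sum of simple $D$-modules with filtrations. The filtration on each summand depends only on that summand, up to a shift. This holds on an open subset of each strict support by \cite[1.13]{Del87}, and Saito's formula for the filtration on a minimal extension is functorial. Thus $\gr M$ is well defined for any simple constituent $M$ of a mixed Hodge module.

Cuspidal modules have finite monodromy, so this defines $\Sc_N=\gr N$. For an equivariant Hodge module on $\g$, the vector fields of the action preserve the filtration. Their symbols therefore kill the associated graded, which is an object of $\D_G$.

\begin{lem}\label{lem:grind}
Let $P=MU$, and let $\mathcal M$ be an equivariant pure Hodge module on $\m$, or a simple summand of one. Then $\Ind_P\gr\mathcal M\cong\gr\ind_P\mathcal M$.
\end{lem}
\begin{proof}
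The module $\ind_P\mathcal M$ is the direct image of the module $\widetilde{\mathcal M}$ on $X=G\times^P\p$ obtained from $\mathcal M$ by pullback and descent. The canonical bundle of $X$ is trivial. We work over the base point of $G/P$, and write a bar for the projection $\p\to\m$. The sheaf $\gr\widetilde{\mathcal M}$ lives on the subbundle
\[
\{(x,\xi,\bar y)\in\p\times\p\times\m:\ \bar\xi=[\bar x,\bar y]\}\subset T^*X.
\]
There it is the pullback of $\gr\mathcal M$ to the locus $\xi=0$. The codifferential of $X\to\g$ meets this subbundle transversally along $y\in\p$, where it is $(x,y)\mapsto(x,[x,y],\bar y)$. So the derived pullback of $\gr\widetilde{\mathcal M}$ is the Koszul complex of the $\uf$-component of $[x,y]$, namely $\gr\mathcal M\otimes_{A_M}A_P$.

By Laumon's formula, $\Ind_P\gr\mathcal M$ has the same cohomology sheaves as $\gr\ind_P\mathcal M$. By Theorem \ref{thm:lus}(1), both are concentrated in degree zero.
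\end{proof}

\subsection{Data of slope zero}
\begin{lem}\label{lem:HC}
Let $\cf=(L,N,0)$. Then $\G_\cf$ is a Cohen--Macaulay sheaf, independent of $P$. The action of $\C[\z^2]$ on it extends to an action of $\C[\z^2]\rtimes W_\cf$.
\end{lem}
\begin{proof}
Let $\delta$ be the $D$-module of the diagonal in $\z\times\z$. Induce $N\boxtimes\delta$ from $L\times Z$ to $G\times Z$. The result is a semisimple module $\mathcal M$ on $\g\times\z$, and $\gr\mathcal M\cong\G_\cf$ by Lemma \ref{lem:grind}. The support of $\mathcal M$ is finite over $\g$, and its direct image to $\g$ is $\ind_P(N\boxtimes\Oc_\z)$. By Theorem \ref{thm:lus}(4), $\mathcal M$ is the minimal extension of $\mathcal L$ from $Y_0\subset\g\times\z$. It is therefore independent of $P$ and $W_\cf$-equivariant. The Hodge filtration on $\mathcal L$ has a single step, so $W_\cf$ preserves the Hodge filtration on $\mathcal M$.
\end{proof}

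\section{A resolution of the diagonal}
In Sections \ref{sec:tor}--\ref{sec:cuspwt} the group $G$ is semisimple of dimension $d$.

\subsection{Toroidal compactifications}\label{sec:tor}
We recall some facts from \cite[Chapter 6]{BK05} and \cite{BB96}. Choose a smooth projective toroidal compactification $\ol G$ of $G$, with $G\times G$ acting by $(g_1,g_2)g=g_1gg_2^{-1}$. It is given by a smooth fan subdividing the dominant chamber. The boundary $D=\sum D_j$ has simple normal crossings, and its components correspond to the generators $\mu_j$ of the rays.

A cone $\sigma$ gives an orbit with base point $z_\sigma=\lim_{t\to0}\mu(t)$, for $\mu$ in the relative interior of $\sigma$. Write $P_\mu=MU$, and let $T_\sigma$ be the torus generated by the $\mu_j\in\sigma$. The stabilizer of $z_\sigma$ is generated by $U^-\times U$, $T_\sigma\times T_\sigma$ and the diagonal of $M$. For $\mu_i,\mu_j\in\sigma$, the cocharacters $(\mu_i,1)$ and $(1,\mu_i)$ act on the normal line to $D_j$ at $z_\sigma$ with weights $\delta_{ij}$ and $-\delta_{ij}$.

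The action map $(\g\oplus\g)\otimes\Oc\to T_{\ol G}(-\log D)$ is surjective. Its kernel $\kf$ is a bundle of Lie subalgebras, with fibers
\[
\kf_g=\{(\mathrm{Ad}_gx,x)\},\qquad \kf_{z_\sigma}=(\uf^-\oplus\uf)+\Delta\m .
\]
These are Lagrangian for the difference of the invariant forms. Hence $\kf^\perp\cong\kf$ and $T_{\ol G}(-\log D)\cong\kf^*$.

Now fix $j$ and write $P=P_{\mu_j}=MU$. The divisor $D_j$ maps to $G/P^-\times G/P$. Projecting to the second factor gives
\begin{equation}\label{eq:Dj}
D_j=(G\times G)\times^{G\times P}D_j',
\end{equation}
where $D_j'$ is the closure of the $G\times P$-orbit of the base point of $D_j$. The normal subgroup $1\times U\mu_j(\C^*)$ fixes this point, so it acts trivially on $D_j'$. Over $D_j'$ we have $0\oplus\uf\subset\kf\subset\g\oplus\p$. Thus $\kf$ is the preimage of a bundle of subalgebras $\kf'\subset\g\oplus\m$.

\subsection{Kernels}
Let $A(\kf)$ be the sheaf of DG algebras on $\ol G$ obtained by applying the definition of $A_H$ to the fibers of $\kf$. For a divisor $E$ supported on the boundary, define
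\[
\K(E)=R\Gamma\bigl(\ol G,A(\kf)\otimes\Oc(E)\bigr)\in\D_{G\times G}.
\]

\begin{lem}\label{lem:cone}
Let $E\geq0$. The cone of $\K(-E-D_j)\to\K(-E)$ is $\Ind_{G\times P}\F$, where $P=P_{\mu_j}$ and $\F$ has nonnegative weight for $(1,\mu_j)$.
\end{lem}
\begin{proof}
The cone is $R\Gamma(D_j,A(\kf)(-E))$. Over $D_j'$ we have $A(\kf)=A(\kf')\otimes_{A_M}A_P$. By \eqref{eq:Dj} we may take $\F=R\Gamma(D_j',A(\kf')(-E))$. Its weight is the multiplicity of $D_j$ in $E$.
\end{proof}

\subsection{The Hodge module of the diagonal}
Put $\mathcal N=\bigoplus_N N^\vee\boxtimes N$, where $N$ runs over the cuspidal modules and $N^\vee$ is the dual of $N$.

\begin{prop}\label{prop:hodge}\leavevmode
\begin{enumerate}
\item The cohomology sheaves of $\K(0)$ have finite filtrations with the following subquotients. The sheaf $\gr\mathcal N$ occurs once, in degree zero. Every other subquotient is a summand of some $\Ind_{G\times P_\lambda}\F$, where $\lambda\neq0$ and $\F$ has weight zero for $(1,\lambda)$.
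\item In the derived category of equivariant $S_{G\times G}$-modules, the identity of $\gr\mathcal N$ factors as
\[
\gr\mathcal N\to\K(-D)\to\K(0)\to\gr\mathcal N,
\]
where the middle arrow is the natural map.
\end{enumerate}
\end{prop}
\begin{proof}
Let $Y$ be the total space of $\kf$, and let $\jmath:Y^\circ\to Y$ be the part over $G$. The map $a:Y\to\g\oplus\g$ is projective. Let $K_!\to K\to K_*$ be the direct images under $a$ of the Hodge modules $\jmath_!\Oc\to\Oc_Y\to\jmath_*\Oc$.

\emph{Step 1: associated graded.}
Compute with the logarithmic de Rham complex of $Y$. By Laumon's formula, $\gr K_*$ is the direct image from $Y\times(\g\oplus\g)^*$ of the Koszul complex
\[
\omega_Y(D)\otimes\wedge^\bullet T_Y(-\log D).
\]
For $\gr K_!$ one twists by $\Oc(-D)$. Here $\omega_Y(D)=\det\kf^*\otimes\det\kf$ is trivial. The bundle $T_Y(-\log D)$ is an extension of $\kf^*$ by the vertical bundle $\kf$. The vertical part gives a regular sequence, which cuts out $y\in\kf^\perp=\kf$. On this locus, the class in $\kf^*$ of $\xi\in\g\oplus\g$ is sent to $\langle[\xi,x],y\rangle=\langle\xi,[x,y]\rangle$. Hence $\gr(K_!\to K_*)$ is the natural map $\K(-D)\to\K(0)$.

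\emph{Step 2: the boundary.}
The kernel of $\jmath_!\Oc\to\Oc_Y$ and the cokernel of $\Oc_Y\to\jmath_*\Oc$ are extensions of trivial modules on the preimages of intersections of the $D_j$. By \eqref{eq:Dj} and the description of $\kf$ over $D'_j$, the direct image of each of these is induced from some $G\times P_{\mu_j}$.

So the cones of $K_!\to K$ and $K\to K_*$ are built from properly induced complexes. By Theorem \ref{thm:lus}(1), they are left and right orthogonal to $\mathcal N$ in the equivariant derived category. The same holds in the ordinary derived category. Indeed, for a connected group, vanishing of all equivariant cohomology of a bounded complex implies vanishing of its ordinary cohomology.

\emph{Step 3: the cuspidal part.}
By Theorem \ref{thm:lus}(2) for $G\times G$, a simple module on $\g\oplus\g$ is of one of two types. Either it is $V\boxtimes N$ with $N$ cuspidal, or it is a summand of a module properly induced in the second variable.

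Pass to constructible sheaves on $\g/G\times\g/G$, and consider the functor
\[
m_N=\mathrm{pr}_{1*}R\mathcal Hom(\mathrm{pr}_2^*N,-).
\]
It kills modules of the second type. By cleanness, the equivariant $\RHom(N,N')$ is $\C$ for $N'\cong N$ and zero for other cuspidal $N'$. Here we use that the stabilizer of a distinguished nilpotent element has unipotent identity component. Thus $m_N$ sends $V\boxtimes N$ to $V$ and kills all other simple modules. In particular, it is t-exact.

The complex $K_*$ is the direct image of the constant sheaf under the diagonal of $\g/G$. This stack is smooth of dimension zero, so $m_N(K_*)=N^\vee$. Therefore the constituents of $K_*$ of the first type are exactly those of $\mathcal N$, in degree zero. By Step 2, the same is true of $K$.

\emph{Step 4: proof of (1).}
Let $V$ be a constituent of $K_*$ of the second type. For some proper $G\times P$ its restriction is nonzero, and so has a simple quotient $V'$. This is a constituent of an equivariant mixed Hodge module, as restriction is defined on Hodge modules. By adjunction and the decomposition theorem, $V$ is a summand of the induction of $V'$. By Lemma \ref{lem:grind}, $\gr V$ is a summand of $\Ind_{G\times P}\gr V'$. The connected center of the Levi subgroup acts trivially on the equivariant $D$-module $V'$, so the weight is zero. Now (1) follows from the t-exactness of $\gr$.

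\emph{Step 5: proof of (2).}
The complex $K$ is pure. By the decomposition theorem and Step 3, $\mathcal N$ underlies a direct summand of $K$ in $D^b\MHM(\g\oplus\g)$. If all Ext groups between two underlying complexes vanish, so do all Ext groups in $D^b\MHM$. By Step 2, the inclusion of $\mathcal N$ therefore lifts to $K_!$, and the projection extends to $K_*$.

Applying $\gr$ gives the factorization in (2), without equivariance. The two outer maps are equivariant on $H^0$, because maps of $D$-modules between equivariant modules are equivariant. Replace them by their averages over $G\times G$. This does not change them on $H^0$. The composite is an endomorphism of a sheaf, so it is still the identity.
\end{proof}

\subsection{Weights of cuspidal sheaves}\label{sec:cuspwt}
\begin{prop}\label{prop:small}
Each $\Sc_N$ lies in $\TT^\circ_G(0)$.
\end{prop}
\begin{proof}
By Theorem \ref{thm:lus}(3), $\Sc_N|_{\mathfrak t}$ is supported at the origin. So $\Wt\Sc_N$ is the set of weights of $\Sc_N|_0$. Fix $\lambda\neq0$, acting through the first factor of $G\times G$. By Proposition \ref{prop:hodge}(2), it suffices to show that $\K(-D)|_0\to\K(0)|_0$ is zero on cohomology in weights at least $\eta_\lambda$.

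This map is $R\Gamma(\ol G,\V(-D))\to R\Gamma(\ol G,\V)$, where $\V$ is filtered with associated graded $\wedge(\kf^*\oplus\kf\oplus\kf)$. We apply Lemma \ref{lem:BB}.

Consider a point of a fixed component $F$. After conjugation, the point is $z_\sigma$ and $\lambda$ becomes $\sum c_j\mu_j$, with $\mu_j\in\sigma$. The nonzero weights on the tangent space are among those of $\uf$ and the $c_j$. The nonzero weights on $\kf$ are those of $\uf^-$. Let $\eta_+$ and $-\eta_-$ be the sums of the positive and negative weights on $\uf$, so that $\eta_++\eta_-=\eta_\lambda$. The top weight of $\V$ is at most $2\eta_-+\eta_+$. The weight of $\det N_F$ is $-\eta_-+\sum_{c_j<0}c_j$, and that of $\Oc(-D)$ is $-\sum c_j$. The pieces for $\V$ and $\V(-D)$ therefore have weights at most
\[
\eta_\lambda+\sum_{c_j<0}c_j\qquad\text{and}\qquad\eta_\lambda-\sum_{c_j>0}c_j,
\]
respectively. So no weight above $\eta_\lambda$ occurs.

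For $\V$, weight $\eta_\lambda$ requires all $c_j\geq0$. Then all tangent weights are nonnegative, and $X_F$ is the open cell. For $\V(-D)$, it requires all $c_j\leq0$. Then all tangent weights are nonpositive, and $X_F=F$ is the closed cell. Thus a class of weight $\eta_\lambda$ for $\V(-D)$ is supported on the closed cell, while a class of this weight for $\V$ is detected on the open cell. These cells are disjoint, so the map is zero.
\end{proof}

\subsection{The cuspidal category}
Let $D^b(A_Z)$ be the derived category of DG $A_Z$-modules with finitely generated cohomology, without equivariance. It is generated by $\C[\z^2]$, whose Ext algebra is
\[
R=\C[\z^2]\otimes\Sym(\z[-2]).
\]

\begin{thm}\label{thm:cusp}
Let $G=G'\times Z$, with $G'$ semisimple and $Z$ a torus. The functors $\Sc_N\boxtimes-$, for $N$ cuspidal for $G'$, give an equivalence
\[
\bigoplus_N D^b(A_Z)\xrightarrow{\ \sim\ }\TT_G^\circ(0).
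\]
\end{thm}
\begin{proof}
The functors land in $\TT_G^\circ(0)$ by Proposition \ref{prop:small}. Let $\E\in\TT_G^\circ(0)$. Forgetting the action of $A_Z$, view it as a complex on $\CC_{G'}$, and put $\E_N=\RHom_{\CC_{G'}}(\Sc_N,\E)$. We claim that
\begin{equation}\label{eq:key}
H^*(\E)\cong\bigoplus_N\Sc_N\otimes H^*(\E_N)
\end{equation}
as representations of $G'$ graded by cohomological degree.

Write $S=S_{G'}$, $A=A_{G'}$ and $d=\dim G'$, and form the kernels $\K(E)$ for $G'$. For a finite-dimensional representation $V$ of $G'$, put
\[
\Psi(\K)=\RHom_{\CC_{G'\times G'}}\bigl(\K,(A\otimes V)\boxtimes\E\bigr).
\]
Apply Proposition \ref{prop:adj} to the group $G'\times G$ and objects of the form $\F\boxtimes A_Z$. It shows that $\Psi$ kills $\Ind_{G'\times P_\lambda}\F$ whenever $\lambda\neq0$ and $\F$ has nonnegative weight for $(1,\lambda)$. We now compute $\Psi(\K(0))$ in two ways.

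By Lemma \ref{lem:cone}, $\Psi(\K(0))\cong\varinjlim_k\Psi(\K(-kD))$. By Serre duality on the compactification, $\Psi(\K(-kD))$ is the invariant cohomology of a fixed bounded below complex twisted by $\Oc(kD)$. The colimit is the invariant cohomology over the open orbit $G'$. This orbit has the diagonal as its stabilizer, so
\[
\Psi(\K(0))\cong\RHom_{A\otimes A}\bigl(A,(A\otimes V)\boxtimes\E\bigr)^{G'}[d].
\]
We have $A\cong\Hom_S(A,S)[d]$, and $A$ is the quotient of $S\otimes A$ by a regular sequence of length $2d$. Hence
\[
\Psi(\K(0))\cong\RHom_{S\otimes A}(A,S\otimes V\otimes\E)^{G'}[2d]\cong(V\otimes\E)^{G'}.
\]

On the other hand, Proposition \ref{prop:hodge}(1) gives
\[
\Psi(\K(0))\cong\Psi(\gr\mathcal N)\cong\bigoplus_N(V\otimes\DD\Sc_{N^\vee})^{G'}\otimes\E_N .
\]
Since $\gr$ commutes with duality, $\DD\Sc_{N^\vee}$ lies in degree zero and is isomorphic to $\Sc_N$ as a representation. Letting $V$ vary proves \eqref{eq:key}.

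The ring $(S/\operatorname{Ann}\Sc_N)^{G'}$ is finite-dimensional, by Theorem \ref{thm:lus}(3). So each irreducible representation occurs in $\Sc_N$ with finite multiplicity. Take $Z=1$ and $\E=\Sc_{N'}$ in \eqref{eq:key}. The identity of $\Sc_{N'}$ already accounts for the whole left side. Hence $\RHom(\Sc_N,\Sc_{N'})$ is $\C$ for $N=N'$ and zero otherwise. By the K\"unneth formula, our functor is fully faithful.

For general $\E$, the $A_Z$-module $\E_N$ is bounded by \eqref{eq:key}. Each of its cohomology groups is finitely generated over $(S/\operatorname{Ann}\Sc_N)^{G'}\otimes S_Z$, hence over $S_Z$. So $\E_N\in D^b(A_Z)$. The cone $\E'$ of the evaluation map $\bigoplus_N\Sc_N\boxtimes\E_N\to\E$ lies in $\TT_G^\circ(0)$ and has $\E'_N=0$ for all $N$. By \eqref{eq:key}, $\E'=0$.
\end{proof}

\section{The decomposition}

\subsection{Central slopes}
\begin{thm}\label{thm:central}
Let $\nu$ be $W$-invariant. Then $\TT_G(\nu)$ is the orthogonal direct sum of the $\D_\cf$, over conjugacy classes of cuspidal data of slope $\nu$. For each of these, $\Ext^*(\G_\cf,\G_\cf)\cong R\rtimes W_\cf$.
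\end{thm}
\begin{proof}
Passing to a central cover and twisting by a character, we may assume $\nu=0$. By Theorem \ref{thm:cusp}, $\F_\cf\in\TT_L^\circ(0)$ and $\Ext^*(\F_\cf,\F_\cf)=R$, and the objects $\F_\cf$ for distinct $N$ are orthogonal. By Proposition \ref{prop:mackey}, $\G_\cf\in\TT_G(0)$.

\emph{Orthogonality.}
Let $\cf_1,\cf_2$ be two data, and write $\G_{\cf_1}=\Ind_{P_\lambda}\F_{\cf_1}$. Proposition \ref{prop:adj} gives
\begin{equation}\label{eq:hom}
\RHom(\G_{\cf_1},\G_{\cf_2})\cong\RHom(\F_{\cf_1},r^0_\lambda\G_{\cf_2}).
\end{equation}
Suppose $\dim L_2\geq\dim L_1$. By Proposition \ref{prop:mackey}, $r^0_\lambda\G_{\cf_2}$ is filtered by the $w\F_{\cf_2}$ with $wL_2w^{-1}=L_1$. So \eqref{eq:hom} vanishes unless the data are conjugate. If $\dim L_2<\dim L_1$, apply $\DD$ to exchange the two objects. The same argument, applied to the objects $\DD\F_{\cf_i}\in\TT^\circ_{L_i}(0)$, gives zero.

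\emph{The Ext algebra.}
Take $\cf_1=\cf_2=\cf$, and put $E=\Ext^*(\G_\cf,\G_\cf)$. The pieces of \eqref{eq:hom} have cohomology $\Ext^*(\F_\cf,w\F_\cf)$, for $w\in W_\cf$. By Theorem \ref{thm:lus}(4), this is the $R$-bimodule $R_w$ obtained from $R$ by twisting one action by $w$. All pieces lie in even degrees, so $E$ is an iterated extension of the $R_w$.

The $R_w$ are coordinate rings of linear subspaces of $\z^3\times\z^3$ of equal dimension. Since $W_\cf$ acts faithfully on $\z$, two of them meet in codimension at least $3$ in each. So $\Ext^1_{R\otimes R}(R_w,R_{w'})=0$ for $w\neq w'$. Thus
\[
E=\bigoplus_wRe_w,\qquad \deg e_w=0,\qquad e_wr=w(r)e_w .
\]
The summand $\C[\z^2]e_w$ consists of the elements of $E^0$ that intertwine the action of $\C[\z^2]$ by $w$. Hence $e_we_{w'}\in\C[\z^2]e_{ww'}$. Likewise, the automorphism $w$ from Lemma \ref{lem:HC} equals $f_we_w$, for a nonzero $f_w\in\C[\z^2]$. The identity $w=ww^{-1}w$ shows that $f_w^2$ divides $f_w$. So $f_w$ is a unit, and $E=R\rtimes W_\cf$.

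\emph{Generation.}
We use induction on $\dim G$. Let $\E\in\TT_G(0)$, and let $\cf$ be a datum with $L\neq G$. Then
\[
\Ext^*(\G_\cf,\E)=\Ext^*(\F_\cf,r^0_\lambda\E),\qquad r_\lambda^0\E\in\TT_L(0).
\]
By the theorem for $L$, this is finitely generated over $R$. As $R\rtimes W_\cf$ is noetherian of finite global dimension, $\RHom(\G_\cf,\E)$ is a perfect module over $\mathbf E_\cf=\RHom(\G_\cf,\G_\cf)$. We can therefore form the cone $\E'\in\TT_G(0)$ of
\[
\bigoplus_{\cf:\,L\neq G}\RHom(\G_\cf,\E)\otimes^L_{\mathbf E_\cf}\G_\cf\longrightarrow\E .
\]
The source lies in the sum of the $\D_\cf$, and $\E'$ is right orthogonal to these $\G_\cf$.

Let $\lambda$ be noncentral. By transitivity and Lemma \ref{lem:HC}, $\Ind_{P_\lambda}$ takes each generator of $\TT_{M_\lambda}(0)$ to one of these $\G_\cf$. So $r_\lambda^0\E'$ is right orthogonal to all generators of $\TT_{M_\lambda}(0)$, and it vanishes. Thus $\E'\in\TT_G^\circ(0)$. By Theorem \ref{thm:cusp}, this category is the sum of the $\D_\cf$ with $L=G$.
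\end{proof}

\subsection{All slopes}
\begin{prop}\label{prop:slopes}
For each rational weight $\nu$, the functor $\Ind_{P_\nu}:\TT_{M_\nu}(\nu)\to\D_G$ is fully faithful. The images generate $\D_G$ as a triangulated category. There are no nonzero morphisms from the image for $\nu$ to the image for $\nu'$ if $|\nu|\geq|\nu'|$ and $\nu'\notin W\nu$.
\end{prop}
\begin{proof}
Using the inner product, let $\lambda$ be a cocharacter that is a positive multiple of $\nu$. Put $k=\langle\lambda,\nu\rangle$ and $M=M_\nu$. Objects of $\TT_M(\nu)$ have $\lambda$-weight $k$. If $|\nu'|\leq|\nu|$ and $\nu'\neq\nu$, then $\langle\lambda,\nu'\rangle<k$. Semiorthogonality now follows from Propositions \ref{prop:adj} and \ref{prop:mackey}.

Let $\mathscr B$ be the category of objects whose weights lie within distance $|\nu|$ of $\Pi$. Such a weight $\chi$ satisfies $\langle\lambda,\chi\rangle\leq\eta_\lambda+k$, with equality only if $\chi\in\nu+\det\uf_\lambda+\Pi_M$. So $r^k_\lambda$ maps $\mathscr B$ to $\TT_M(\nu)$. By Proposition \ref{prop:mackey}, $\Ind_{P_\nu}$ maps $\TT_M(\nu)$ to $\mathscr B$, and $r_\lambda^k\Ind_{P_\nu}\cong\mathrm{id}$, since only the trivial double coset contributes. The two functors are adjoint by Proposition \ref{prop:adj}. For an adjunction, any such natural isomorphism forces the unit to be invertible \cite[A1.1.1]{Joh02}. So $\Ind_{P_\nu}$ is fully faithful.

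For generation, write each weight as $\chi=\pi+\nu(\chi)$, where $\pi$ is the nearest point of $\Pi$. The vector $\nu(\chi)$ is rational. Given $\E$, choose $\nu=\nu(\chi)$ of maximal length among $\chi\in\Wt\E$. If $\nu=0$, then $\E\in\TT_G(0)$. Otherwise $\E\in\mathscr B$, and we let $\E'$ be the cone of the counit $\Ind_{P_\nu}r_\lambda^k\E\to\E$. Then
\[
r^k_\lambda\E'=0,\qquad \Wt\E'\subset\Wt\E\cup\bigl(\Pi+\conv(W\nu)\bigr).
\]
By the first condition, no $\chi\in\Wt\E'$ has $\nu(\chi)\in W\nu$. By the second, any new weight has $|\nu(\chi)|<|\nu|$. Only finitely many weights lie within a given distance of $\Pi$. So after finitely many steps we reach $\TT_G(0)$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
By transitivity, $\G_\cf$ is induced along $P_\nu$ from the corresponding object for $M_\nu$. That object is independent of $P$ by Lemma \ref{lem:HC}. Two data of slope $\nu$ are conjugate in $G$ exactly when they are conjugate in $M_\nu$. So (1) and (2) follow from Proposition \ref{prop:slopes} and Theorem \ref{thm:central} for $M_\nu$.

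For (3), put $H=\C[\z^2]\rtimes W_\cf$, a noetherian ring of finite global dimension. Since $\mathbf E_\cf$ has no negative cohomology, there is a map $H\to\mathbf E_\cf$. For finitely generated right $H$-modules $V,V'$ we have
\[
\RHom(V\otimes^L_H\G_\cf,\,V'\otimes_H^L\G_\cf)\cong\RHom_H(V,\,V'\otimes^L_H\mathbf E_\cf).
\]
By (2), the cohomology of $\mathbf E_\cf$ is free over $H$ and lies in degrees $0,2,4,\dots$. So the left side agrees with $\RHom_H(V,V')$ in degrees at most $1$. The objects $V\otimes_H^L\G_\cf$ therefore form the heart of a bounded t-structure on the triangulated category that they generate \cite[1.3.13--1.3.14]{BBD82}, and this heart is equivalent to $\Coh^{W_\cf}(\z^2)$. That category contains $\G_\cf$ and is idempotent complete \cite{LC07}, so it equals $\D_\cf$. \qed

\section{The general linear group}\label{sec:GL}

\subsection{The Catalan DG module}
The group $\SL_n$ has one cuspidal module for each faithful character $\zeta\mapsto\zeta^m$ of its center, and no others \cite{Lus84}. It extends a local system of rank one on the regular nilpotent orbit. We write $\Sc_{m/n}$ for its associated graded.

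Let $c=m/n$ with $m,n$ coprime. Let $B\subset G=\SL_n$ be the upper triangular Borel subgroup, with nilradical $\n$. Put $\mu=(\lfloor ic\rfloor-\lfloor(i-1)c\rfloor)_{i=1}^n$. The Catalan DG module is
\[
\A'_c=R\Gamma\bigl(G/B,\ G\times^B(\C_\mu\otimes\C[\n^2]\otimes\wedge[\n,\n]^*)\bigr)\in\D_G,
\]
with the Koszul differential of the commutator $\n^2\to[\n,\n]$. Both $\A'_c$ and $\Sc_c$ become $\GL_n$-equivariant by letting scalars act with weight $m$.

\begin{lem}\label{lem:cat}
The object $\A'_c$ lies in $\TT^\circ_{\SL_n}(0)$.
\end{lem}
\begin{proof}
This estimate is known; compare \cite{PT24}. The support consists of nilpotent pairs, so we restrict to the origin. We apply Lemma \ref{lem:BB} to the bundle with fiber $\C_\mu\otimes\wedge(\mathfrak b\oplus\mathfrak b\oplus[\n,\n]^*)$. After conjugating $\lambda\neq0$, we may work at the base point of $G/B$.

Let $a_i=\langle\lambda,\alpha_i\rangle$ for the simple roots $\alpha_i$. We have $\mu=-\sum_{i<n}\{ic\}\alpha_i$, where $0<\{ic\}<1$ is the fractional part. Let $\eta_+$ and $-\eta_-$ be the sums of the positive and negative weights on $\n$. The weights of the piece are at most
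\[
\langle\lambda,\mu\rangle+2\eta_++\Bigl(\eta_--\sum_i\max(0,-a_i)\Bigr)-\eta_+
=\eta_\lambda-\sum_i\bigl(\{ic\}a_i+\max(0,-a_i)\bigr).
\]
Each term of the last sum is nonnegative, and it is positive when $a_i\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
The center of $\SL_n$ acts on $\A'_c$ by $\zeta^m$. By Lemma \ref{lem:cat} and Theorem \ref{thmB}, $\A'_c\cong\Sc_c\otimes V$ for a graded vector space $V$.

Restrict to the locus where $x$ is regular. A regular nilpotent $x$ lies in a unique Borel subalgebra, and $\operatorname{ad}x:\n\to[\n,\n]$ is surjective. So $\A'_c$ restricts to a line bundle on the conormal bundle of the regular nilpotent orbit. The same is true of $\Sc_c$. Hence $V=\C$ in degree zero. As $\Hom(\Sc_c,\A'_c)$ is one-dimensional, the isomorphism is homogeneous for the bigrading. This proves (1).

We write $\TT_{\GL_n}(m/n)$ for $\TT_{\GL_n}(\nu)$ with $\nu=(m/n,\dots,m/n)$. There is exactly one cuspidal datum of this slope. It has $L=(\GL_{n/k})^k$ and $W_\cf=S_k$. So (3) follows from Theorem \ref{thm:central} and Lemma \ref{lem:HC}.

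In \cite{PT24} the quasi-BPS category is defined by asking that the underlying $S_G$-module be generated by modules $V_\chi\otimes S_G$ with $\chi\in\nu+\Pi$. Such objects lie in our category. Conversely, the generator $\G_\cf$ is graded, so its minimal free resolution has this form. The two definitions therefore agree.

For $k=1$ the datum has $L=G$, and the first claim of (2) follows from Theorem \ref{thm:cusp}. The reduced category is defined by omitting the trace of the commutator, which replaces $A_Z$ by $S_Z=\C[\C^2]$. Its objects are in particular $A_G$-modules, so they satisfy \eqref{eq:key}. The last paragraph of the proof of Theorem \ref{thm:cusp} then applies with $S_Z$ in place of $A_Z$. \qed

\end{document}
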